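\documentclass[12pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newtheorem{eg}{Example}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CT}{\operatorname{CT}}

\title[The Gukov--Manolescu series of an arbitrary knot]{Cyclotomic denominators and the Gukov--Manolescu series of an arbitrary knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gukov and Manolescu predicted that the Melvin--Morton--Rozansky expansion of every knot comes from a two-variable series with integer coefficients. Park proved this for homogeneous braid links. We prove an integrality theorem for all knots: the expansion is a finite sum $\sum_i\Phi_i(\hbar)F_i(x,q)$, where each $F_i$ has coefficients in $\Z[q^{\pm1},(1-q^k)^{-1}:k\ge1]$ and is annihilated by the quantum $A$-polynomial. The module spanned by the $F_i$ is a knot invariant. It follows that every knot has a series whose coefficients are integral $q$-series converging for $0<|q|<1$, which satisfies the predicted recursion and has the predicted limits at all roots of unity. This series depends on finitely many choices. We show that Borel summation cannot always make these choices, and that Park's conjecture on inverted Habiro series fails for some knots.
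\end{abstract}

\tableofcontents

\section{Introduction}
The invariants $\hat Z$ of \cite{GPPV} are expected to be $q$-series with integer coefficients, and their integrality is the main reason to hope for a categorification. For knot complements, Gukov and Manolescu \cite{GM} turned this expectation into a statement about the colored Jones polynomials. Put $q=e^\hbar$ and $x=q^n$. The Melvin--Morton--Rozansky expansion \cite{BG,R} is
\begin{equation}\label{eq:MMR}
J_{K,n}(q)=\frac1{\Delta_K(x)}+\frac{P_1(x)}{\Delta_K(x)^3}\hbar+\frac{P_2(x)}{\Delta_K(x)^5}\hbar^2+\cdots .
\end{equation}
Expanding each term at $x=0$ gives $\sum_{m\in\Z}f_m(\hbar)x^m$, with $f_m\in\Q[[\hbar]]$. Conjecture 1.5 of \cite{GM} says that, for every knot, Borel summation turns this into a series $f_K(x,q)=F_K(x,q)/(x^{1/2}-x^{-1/2})$ with integer coefficients. Conjecture 1.6 says that $f_K$ is annihilated by the quantum $A$-polynomial and tends to $1/\Delta_K$ as $q\to1$. Limits at the other roots of unity were predicted in \cite{GHNPPS}.

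Park \cite{P1,P2} constructed $F_K$ whenever a certain inverted state sum converges. This covers homogeneous braid links, and all fibered knots up to 12 crossings \cite{P2,OSSS}. See \cite{P3} for a dynamical interpretation and \cite{PS} for links. In these cases every $f_m$ is a Laurent polynomial in $q$. That cannot happen when $\Delta_K$ is not monic, and already for $\mathbf 5_2$ the series $f_m$ diverge. The $q$-holonomicity theorem \cite{GL} shows that the $f_m$ span a finite-dimensional space over $\Q(q)$. It does not control the denominators that appear when the recursion is solved, so it gives no integrality.

In this paper we control these denominators for every knot. Let
\[
R=\Z[q^{\pm1}]\bigl[(1-q^k)^{-1}:k\ge1\bigr]\subset\Z((q)).
\]
Our main theorem says that the $f_m$ span a free $R$-module of finite rank. In other words,
\[
\sum_{m}f_m(\hbar)x^m=\sum_{i=1}^r\Phi_i(\hbar)\,F_i(x,q),\qquad F_i\in R[[x^{\pm1}]].
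\]
The whole dependence on $x$ is thus carried by integral series, and all that remains to be resummed is a list of $r$ series in $\hbar$ alone. Park's theorem is a case with $r=1$.

Two small examples show the mechanism of the proof. Shifting the summation variable in $\psi_m=\sum_{k\ge0}(-1)^kq^{k(k+1)/2+mk}$ and in $\gamma_m=\sum_{k\ge0}q^{mk}$ gives
\[
\psi_m=1-q^{m+1}\psi_{m+1},\qquad \gamma_m=1+q^m\gamma_m .
\]
The first relation moves $m$ toward $0$ with no division. The second returns to its starting point, but it picks up a power of $q$ on the way, so it can be solved after dividing by $1-q^m$. We embed the state sum in a family indexed by a lattice and show that, in every direction of the lattice, one of these two things happens. The argument does not depend on the signature of the quadratic form in the exponent of $q$, so it applies to every knot diagram.

\subsection*{Organization of the paper}
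Section \ref{sec:int} proves the main theorem (Theorem \ref{thm:main}), simultaneously at all roots of unity. It rests on a general finiteness theorem for $q$-hypergeometric families (Theorem \ref{thm:fin}).

Section \ref{sec:series} deduces that every knot has an integral series with the properties in Conjecture 1.6 of \cite{GM} and the limits in \cite{GHNPPS} (Theorem \ref{thm:series}). The module spanned by the $F_i$ is canonical, but this single series is not. It requires a choice of $q$-series for each $\Phi_i$, and we do not claim that our choice counts BPS states.

Section \ref{sec:Habiro} concerns two stronger predictions. Conjecture 1.5 of \cite{GM}, read coefficient by coefficient, fails for the mirror of $\mathbf5_2$. The inverted Habiro series predicted by Conjecture 2 of \cite{P2} exists when $\deg\Delta_K$ equals the genus, but not in general.

\subsection*{Notations}
The polynomial $J_{K,n}$ is colored by the $n$-dimensional representation and equals $1$ on the unknot. The Alexander polynomial is symmetric, $\Delta_K(1)=1$, and $\deg\Delta_K$ is its top exponent. For $a\in\Z$, let $(w)_a=(w;q)_\infty/(q^aw;q)_\infty$, a rational function. We set $\qbin ad=(q^{a-d+1})_d/(q)_d$ for $d\ge0$ and $\qbin ad=0$ for $d<0$, and similarly for $\binom ad$. Then
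\begin{equation}\label{eq:qbt}
(w)_a=\sum_d(-1)^dq^{d(d-1)/2}\qbin ad w^d\qquad(a\in\Z).
\end{equation}
The symbol $\CT_w$ is the constant term of the Laurent expansion at $w=0$.

A \emph{recursion} of $K$ is an operator $\sum c_{ij}(q)x^iy^j$, with $c_{ij}\in\Z[q^{\pm1}]$, such that $\sum c_{ij}q^{in}J_{K,n+j}=0$ for all large $n$. The quantum $A$-polynomial is one. On functions of $x$, the operator $y$ acts by $x\mapsto qx$.

The ring $R$ is a principal ideal domain. Indeed, every maximal ideal of $\Z[q]$ has finite residue field, so it contains $q$ or some $1-q^k$. Hence $R$ is a unique factorization domain of dimension one. The elements $1\pm q^k$ with $k\ne0$ are units of $R$.

\section{Integrality of the loop expansion}\label{sec:int}

\subsection{The main theorem}
Whenever a root of unity $\zeta$ of order $p$ is fixed, we put $q=\zeta e^\hbar$. This makes $\C((\hbar))$ a torsion-free $R$-module.

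\begin{prop}\label{prop:loop}
There is a unique $J_K^\zeta\in\C(x)[[\hbar]]$, with coefficients regular where $x^p=1$, such that $J^\zeta_K(q^n,\hbar)=J_{K,n}(q)$ for all $n\ge1$. It is annihilated by every recursion of $K$.
\end{prop}

For $\zeta=1$ this is \eqref{eq:MMR}; see \cite{GW} for related work at other roots of unity. We will reprove the proposition along the way. Habiro's cyclotomic expansion \cite{Hab} shows that $J_K^\zeta$ is invariant under $x\mapsto x^{-1}$. Willetts \cite{W} proved that
\begin{equation}\label{eq:ADO}
J_K^\zeta(x,0)=\mathrm{ADO}_p(x)/\Delta_K(x^p),
\end{equation}
where $\mathrm{ADO}_p$ is the suitably normalized Akutsu--Deguchi--Ohtsuki polynomial.

Expand each coefficient of $J_K^\zeta$ at $x=0$, and write $J_K^\zeta=\sum_{m\in\Z}f_m^\zeta(\hbar)x^m$. Fix a set $Z$ of roots of unity that contains $1$ and is stable under complex conjugation. Let
\[
N_K^Z\subset\prod_{\zeta\in Z}\C((\hbar))
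\]
be the $R$-module spanned by the vectors $f_m=(f_m^\zeta)_{\zeta\in Z}$. For $Z=\{1\}$ we write $N_K$.

\begin{thm}\label{thm:main}
For every knot $K$, the $R$-module $N^Z_K$ is free of finite rank $r$. There are $F_1,\dots,F_r\in R[[x^{\pm1}]]$ and $\Phi_i^\zeta\in\C[[\hbar]]$ with the following properties.
\begin{enumerate}
\item For every $\zeta\in Z$, we have $J_K^\zeta=\sum_{i=1}^r\Phi_i^\zeta(\hbar)F_i(x,q)$, coefficient by coefficient in $x$.
\item Each $F_i$ is annihilated by every recursion of $K$.
\item The $R$-span of the $F_i$ depends only on $K$ and $Z$.
\end{enumerate}
\end{thm}

\subsection{The state sum and its shifts}
Present $K$ as a braid closure, with the leftmost strand open and of index $0$. We use the $R$-matrices of \cite{P1,P2}. For $x=q^n$, the polynomial $J_{K,n}$ is a sum over labelings of the segments by indices in $\{0,\dots,n-1\}$. A closed strand of index $i$ contributes $x^{1/2}q^{-1/2-i}$. A crossing with bottom indices $i,j$ and top indices $i',j'$, where $i+j=i'+j'$, contributes
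\begin{align*}
&(q/x)^{\frac{j+j'+1}2}\,q^{jj'}\qbin{i}{i-j'}(q^{j+1}x^{-1})_{i-j'}&&\text{if it is positive},\\
&(x/q)^{\frac{i+i'+1}2}\,q^{-ii'}\qbin{j}{j-i'}_{q^{-1}}(q^{-i-1}x;q^{-1})_{j-i'}&&\text{if it is negative}.
\end{align*}

At each crossing $\gamma$, one strand hands $d_\gamma\ge0$ units to the other, where $d_\gamma=i-j'$ or $j-i'$ respectively. Let $C$ be the set of crossings. Number the passages through crossings from $1$ to $2|C|$ along the knot. Let $o(\gamma)$ be the passage that gives at $\gamma$, and $u(\gamma)$ the one that receives. The index after passage $t$ is
\[
n_t(d)=\sum_{u(\gamma)\le t}d_\gamma-\sum_{o(\gamma)\le t}d_\gamma .
\]
Put $a_\gamma=n_{o(\gamma)-1}$ and $b_\gamma=n_{u(\gamma)-1}$. These are integral linear forms in $d$. For either sign of the crossing, its weight is a signed monomial times $\qbin{a_\gamma}{d_\gamma}(q^{b_\gamma+1}x^{-1})_{d_\gamma}$.

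No half-integral powers survive in the product. The prefactors above equal $(q/x)^{j+1/2}$ and $(x/q)^{i+1/2}$ times $(x/q)^{(j-j')/2}$. The sum of $j-j'$ over all crossings is zero, because it measures the change in $\sum_k k\cdot(\text{index in column }k)$ along the braid. Also, the number of crossings plus the number of closed strands is even. Using \eqref{eq:qbt}, we get
\begin{equation}\label{eq:state}
J_{K,n}=\sum_{d\in\Z^C}(-1)^{\sigma(d)}q^{\Theta(d)}x^{\kappa(d)}\prod_{\gamma\in C}\CT_w\bigl(w^{-d_\gamma}(w)_{a_\gamma}\bigr)\,(q^{b_\gamma+1}x^{-1})_{d_\gamma}\Big|_{x=q^n}.
\end{equation}
Here $\sigma$ and $\kappa$ are integral affine functions, and $\Theta$ is an integer-valued quadratic polynomial. We may sum over all $d$. Terms with some $d_\gamma<0$ vanish. In any other term, consider the first index along the knot that leaves $\{0,\dots,n-1\}$, if there is one. Either $0\le a_\gamma<d_\gamma$ and the binomial vanishes, or $b_\gamma<n\le b_\gamma+d_\gamma$ and the factor $1-q^nx^{-1}$ occurs.

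Now free $x$ and shift everything. For $\alpha=(\alpha^1_\gamma,\dots,\alpha^4_\gamma)_{\gamma\in C}\in\Z^{4|C|}$ and $\mu=(\mu_0,\mu',\mu'')\in\Z\times\Z^C\times\Z^C$, define
\begin{multline}\label{eq:W}
W(\alpha,\mu)=\sum_{d\in\Z^C}(-1)^{\sigma(d)}q^{\Theta(d)+\mu''\cdot d}x^{\kappa(d)+\mu_0}\\
\times\prod_{\gamma\in C}\CT_{w_\gamma}\Bigl(w_\gamma^{\mu'_\gamma-d_\gamma}\frac{(q^{\alpha^1_\gamma}w_\gamma)_\infty}{(q^{a_\gamma+\alpha^2_\gamma}w_\gamma)_\infty}\Bigr)\frac{(q^{b_\gamma+\alpha^3_\gamma}x^{-1})_\infty}{(q^{b_\gamma+d_\gamma+\alpha^4_\gamma}x^{-1})_\infty}.
\end{multline}
Each ratio is a rational function. The sum in \eqref{eq:state} is $W(\alpha^\circ,0)$, where $\alpha^\circ_\gamma=(0,0,1,1)$.

\begin{lem}\label{lem:rat}
Put $q=\zeta e^\hbar$. At each order in $\hbar$, the sum \eqref{eq:W} converges $(x^p-1)$-adically to a rational function of $x$.
\end{lem}

\begin{proof}
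Fix integers $a_0,n_0$. For all $a',n'\in\Z$,
\begin{equation}\label{eq:poch}
(q^{pa'+a_0}w)_{pn'+n_0}=(1-w^p)^{n'}\sum_{k\ge0}P_k\,\hbar^k,\qquad P_k\in\C[a',n',w,(1-w^p)^{-1}].
\end{equation}
To see this, note that the product of $p$ consecutive factors starting with $1-q^{pl+a_0}w$ is $1-w^p$ times the exponential of an element of $\hbar\,\C[l,w,(1-w^p)^{-1}][[\hbar]]$. The sum of a polynomial over consecutive $l$ is a polynomial in the endpoints. The $|n_0|$ remaining factors have expansions of the required form.

Split \eqref{eq:W} according to $d=pd'+d_0$, and apply \eqref{eq:poch} with $w=w_\gamma$ and with $w=x^{-1}$. The factor $(-1)^{\sigma(d)}\zeta^{\Theta(d)+\mu''\cdot d}$ is periodic in $d'$, so it is a linear combination of characters. Hence each coefficient of $\hbar^k$ is a finite $\C(x)$-linear combination of sums
\[
\sum_{d'}P(d')\prod_\gamma\binom{a_\gamma(d')+i_\gamma}{d'_\gamma+j_\gamma}\beta_\gamma^{d'_\gamma},\qquad \beta_\gamma=\eta_\gamma\, x^{p\kappa_\gamma}(1-x^{-p}).
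\]
Here $P$ is a polynomial, $i_\gamma,j_\gamma,\kappa_\gamma$ are integers, and the $\eta_\gamma$ are roots of unity. These sums converge, since $d'$ is bounded below and $x^p-1$ divides $\beta_\gamma$. We can shift $d'$ to remove $j$, and produce $P$ by applying the operators $\beta_\gamma\partial/\partial\beta_\gamma$. So it suffices to show that
\[
G(\beta)=\sum_{d\ge0}\beta^d\prod_\gamma\binom{a_\gamma(d)+i_\gamma}{d_\gamma}
\]
is a rational function of independent variables $\beta_\gamma$, regular at $\beta=0$.

Put $\varphi_\gamma(z)=\prod_{\gamma'}(1+z_{\gamma'})^{\partial a_{\gamma'}/\partial d_\gamma}$ and $E(z)=\prod_\gamma(1+z_\gamma)^{i_\gamma}$. The Lagrange--Good formula \cite{Go} gives
\[
G(\beta)=\sum_{d\ge0}\beta^d\,[z^d]\bigl(E\varphi^d\bigr)=\frac{E(v)}{\det\bigl(\delta_{\gamma\gamma'}-\beta_\gamma\partial_{\gamma'}\varphi_\gamma(v)\bigr)},
\]
where $v$ is the power series solution of $v_\gamma=\beta_\gamma\varphi_\gamma(v)$. Let $Y_t=\prod_{o(\gamma)>t}(1+v_\gamma)$. Then $\varphi_\gamma(v)=Y_{u(\gamma)}/Y_{o(\gamma)}$, and therefore
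\[
Y_{o(\gamma)-1}=Y_{o(\gamma)}+\beta_\gamma Y_{u(\gamma)},\qquad Y_{u(\gamma)-1}=Y_{u(\gamma)},\qquad Y_{2|C|}=1.
\]
This linear system is invertible at $\beta=0$, where every $Y_t$ equals $1$. So $Y$, $v$ and $G$ are rational and regular at $\beta=0$.
\end{proof}

Lemma \ref{lem:rat} is a variant of Rozansky's rationality argument \cite{R}. Similar binomial sums appear in \cite{GW}.

\begin{proof}[Proof of Proposition \ref{prop:loop}]
Take $J_K^\zeta=W(\alpha^\circ,0)$. Its $d$-th term lies in the ideal $(x^p-1,\hbar)^{\sum\lfloor d_\gamma/p\rfloor}$ of $\C[x^{\pm1}][[\hbar]]$. So its coefficients are regular where $x^p=1$, and it may be evaluated term by term at $x=q^n$. This gives \eqref{eq:state}.

An element of $\C[[x-1,\hbar]]$ that vanishes at $x=e^{n\hbar}$ for infinitely many $n$ is zero, as one sees from its lowest homogeneous part. Taking $n$ divisible by $p$ proves uniqueness. The same remark shows that a recursion applied to $J^\zeta_K$ gives zero.
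\end{proof}

\subsection{A finiteness theorem}
Let $\ell_1,\dots,\ell_N\in\Z^s$, let $\varepsilon_1,\dots,\varepsilon_N\in\{\pm1\}$, and let $A$ be a symmetric $s\times s$ integer matrix. Write $\ell(e)=(\ell_j\cdot e)_j\in\Z^N$, and let $\mathbf 1_j$ be the standard basis of $\Z^N$.

\begin{thm}\label{thm:fin}
Let $V$ be an $R$-module. Suppose that $I:\Z^N\times\Z^s\to V$ satisfies
\begin{align}
I(\alpha-\varepsilon_j\mathbf 1_j,\mu)&=I(\alpha,\mu)-q^{\alpha_j+k_j}I(\alpha,\mu+\ell_j)&&(1\le j\le N),\label{eq:A}\\
I(\alpha,\mu)&=\pm q^{\mu\cdot e+k(e)}I(\alpha+\ell(e),\mu+Ae)&&(e\in\Z^s),\label{eq:B}
\end{align}
where the signs and the integers $k_j$, $k(e)$ do not depend on $(\alpha,\mu)$. Then the values of $I$ span a finitely generated $R$-module.
\end{thm}

The compactness argument below is modeled on that of Bieri and Strebel \cite{BS}. The relation obtained in the degenerate directions plays the role of a Bernstein--Sato equation.

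\begin{proof}
Write $\lambda=(\alpha,\mu)\in\Lambda=\Z^N\times\Z^s$, and let $L=\{(\ell(e),Ae):e\in\Z^s\}$. By \eqref{eq:B}, the submodule $R\,I(\lambda)$ depends only on $\lambda$ modulo $L$. Fix an inner product on $H=(\Lambda/L)\otimes\mathbb R$, and let $|\lambda|$ be the norm of the image of $\lambda$. Only finitely many classes in $\Lambda/L$ have norm below a given bound. Since $A$ is symmetric, the dual space is
\begin{equation}\label{eq:dual}
H^*=\Bigl\{\chi=(\xi,\eta)\in\mathbb R^N\times\mathbb R^s:\ \sum_j\xi_j\ell_j+A\eta=0\Bigr\},\qquad\chi(\lambda)=\xi\cdot\alpha+\eta\cdot\mu .
\end{equation}

\medskip\noindent\textbf{Claim.} \emph{For every nonzero $\chi\in H^*$ there are a finite set $D\subset\Lambda$ on which $\chi<0$, an element $\chi'\in H^*$ with $\langle\chi,\chi'\rangle>0$, and a constant $c$, such that}
\[
I(\lambda)\in\sum_{\delta\in D}R\,I(\lambda+\delta)\qquad\text{\emph{whenever }}\chi'(\lambda)\ne c.
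\]

The claim implies the theorem. Identify $H$ with $H^*$. If $|\lambda|$ is large and the direction of $\lambda$ is close to that of $\chi$, then $\chi'(\lambda)>c$, and
\[
|\lambda+\delta|^2=|\lambda|^2+2\langle\lambda,\delta\rangle+|\delta|^2<|\lambda|^2\qquad(\delta\in D).
\]
Finitely many such neighborhoods of directions cover the unit sphere. So there is a radius $\rho$ such that every $I(\lambda)$ with $|\lambda|>\rho$ is a combination of values at points of smaller norm. By induction, the values with $|\lambda|\le\rho$ span.

To prove the claim, put $u_j=(-\varepsilon_j\mathbf 1_j,0)$ and $v_j=(0,\ell_j)$. Relation \eqref{eq:A} reads
\begin{equation}\label{eq:three}
I(\lambda+u_j)=I(\lambda)-q^{\alpha_j+k_j}I(\lambda+v_j),
\end{equation}
and its three coefficients are units. Suppose that for some $j$ the maximum of $0,\chi(u_j),\chi(v_j)$ is attained only once. Solving \eqref{eq:three} for that term and translating $\lambda$ proves the claim, with $\chi'=\chi$.

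Suppose instead that for every $j$ the maximum is attained at least twice. Consider the elements of $H^*$ that satisfy the same equalities and strict inequalities among these three numbers, for every $j$. They form a relatively open rational cone containing $\chi$. Choose an integral point $\chi'=(\xi',\eta')$ in this cone with $\langle\chi,\chi'\rangle>0$. Put
\[
x_j=\chi'(u_j)=-\varepsilon_j\xi'_j,\qquad y_j=\chi'(v_j)=\ell_j\cdot\eta',
\]
\[
z_j=\varepsilon_j(x_jv_j-y_ju_j)=(y_j\mathbf 1_j,\,-\xi_j'\ell_j).
\]
By \eqref{eq:dual},
\begin{equation}\label{eq:loop}
\sum_jz_j=(\ell(\eta'),A\eta')\in L.
\end{equation}

Write $\equiv$ for equality modulo $\sum_{\delta\in D}R\,I(\lambda+\delta)$, for some finite set $D$ that is independent of $\lambda$ and on which $\chi<0$. Congruences between $I(\lambda)$ and a unit multiple of $I(\lambda+z)$, with $\chi(z)=0$, can be composed and inverted. We show that $\chi(z_j)=0$ and
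\begin{equation}\label{eq:step}
I(\lambda)\equiv\pm q^{-\xi_j'\alpha_j+c_j}I(\lambda+z_j),
\end{equation}
where the sign and $c_j$ do not depend on $\lambda$. There are four cases.
\begin{itemize}
\item If $x_j=y_j=0$, then $z_j=0$ and $\xi'_j=0$.
\item If $x_j=0>y_j$, then $\chi(u_j)=0$ and \eqref{eq:three} gives $I(\lambda)\equiv I(\lambda+u_j)$. Here $\xi_j'=0$ and $z_j$ is a multiple of $u_j$.
\item If $y_j=0>x_j$, then $\chi(v_j)=0$ and $I(\lambda)\equiv q^{\alpha_j+k_j}I(\lambda+v_j)$. Here $z_j=-\xi_j'v_j$.
\item If $x_j=y_j>0$, then $\chi(v_j-u_j)=0$. Relation \eqref{eq:three} at $\lambda-u_j$ gives
\[
I(\lambda)\equiv-q^{\alpha_j+\varepsilon_j+k_j}I(\lambda+v_j-u_j).
\]
Here $z_j=-\xi'_j(v_j-u_j)$.
\end{itemize}
In each case \eqref{eq:step} follows by iterating the congruence or its inverse.

Compose \eqref{eq:step} over all $j$. The step $z_j$ changes no coordinate of $\alpha$ other than $\alpha_j$, so
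\[
I(\lambda)\equiv\pm q^{-\xi'\cdot\alpha+\sum c_j}\,I\Bigl(\lambda+\sum_jz_j\Bigr).
\]
By \eqref{eq:loop}, and \eqref{eq:B} with $e=\eta'$, the last value is $\pm q^{-\eta'\cdot\mu-k(\eta')}I(\lambda)$. Therefore
\[
\bigl(1\pm q^{c-\chi'(\lambda)}\bigr)I(\lambda)\equiv0,\qquad c=\sum_jc_j-k(\eta').
\]
The factor on the left is a unit of $R$ when $\chi'(\lambda)\ne c$. This proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:rat}, for each $\zeta$ we can apply $\CT_x$ to every $\hbar$-coefficient of $W(\alpha,\mu)$. This defines
\[
I(\alpha,\mu)=\bigl(\CT_xW(\alpha,\mu)\bigr)_{\zeta\in Z}\in V=\prod_{\zeta\in Z}\C((\hbar)),\qquad f_m=I\bigl(\alpha^\circ,(-m,0,0)\bigr).
\]

We check the hypotheses of Theorem \ref{thm:fin}, with $N=4|C|$ and $s=1+2|C|$. As a bookkeeping device, write $x=q^{t_0}$, $w_\gamma=q^{t_\gamma}$ and $t=(t_0,(t_\gamma),d)$. The expression under the sum and the constant terms in \eqref{eq:W} is then
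\[
(-1)^{\sigma(d)}q^{Q(t)+\mu\cdot t}\prod_{j=1}^N(q^{\ell_j\cdot t+\alpha_j})_\infty^{\varepsilon_j},\qquad Q(t)=\Theta(d)+t_0\kappa(d)-\sum_\gamma t_\gamma d_\gamma,
\]
for suitable $\ell_j\in\Z^s$ and signs $\varepsilon_j$. The polynomial $Q$ is integer-valued, so its Hessian $A$ is an integer matrix.

The identity $(w)_\infty=(1-w)(qw)_\infty$, applied to the $j$-th factor, gives \eqref{eq:A}. Here $k_j=-1$ if $\varepsilon_j=1$, and $k_j=0$ if $\varepsilon_j=-1$.

Next, $I$ is unchanged by $t\mapsto t+e$. For the coordinates $d_\gamma$ this is a shift of the summation index. For $t_\gamma$ it is the invariance of $\CT_{w_\gamma}$ under $w_\gamma\mapsto qw_\gamma$. For $t_0$ it is the substitution $x\mapsto qx$, the composite of $x\mapsto\zeta x$ and $\exp(\hbar x\partial_x)$. At each order in $\hbar$ this substitution is $(x^p-1)$-adically continuous, so it commutes with the sum, and it preserves $\CT_x$ on $\C(x)[[\hbar]]$. Since $Q(t+e)=Q(t)+Ae\cdot t+Q(e)-Q(0)$, we obtain \eqref{eq:B}.

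Thus $N_K^Z$ lies in a finitely generated torsion-free module over the principal ideal domain $R$, and it is free of finite rank. Choose a basis $\Phi_1,\dots,\Phi_r$. After multiplication by a unit, each $\Phi_i$ is a $\Z[q]$-linear combination of the $f_m$, so $\Phi_i^\zeta\in\C[[\hbar]]$. Write $f_m=\sum_iF_{i,m}\Phi_i$ and $F_i=\sum_mF_{i,m}x^m$. This gives (1).

By Proposition \ref{prop:loop}, a recursion yields the $R$-linear relations
\begin{equation}\label{eq:rec}
\sum_{i,j}c_{ij}(q)\,q^{j(m-i)}f_{m-i}=0\qquad(m\in\Z).
\end{equation}
They hold in each coordinate, which gives (2). Finally, the span of the $F_i$ consists of the series $\sum_m\phi(f_m)x^m$ with $\phi\in\operatorname{Hom}_R(N_K^Z,R)$, which gives (3). \qed

\begin{rmk}
For a homogeneous braid knot, \cite[Theorem 1]{P2} says that every $f_m^1$ lies in $\Z[q^{\pm1}]$, so $N_K$ has rank one. In general one cannot replace $R$ by $\Z[q^{\pm1}]$. For $\mathbf5_2$, the numbers $f_m^1(0)$ are the coefficients of $1/(2x-3+2x^{-1})$, and their denominators are unbounded.
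\end{rmk}

\begin{rmk}
The theorem is not visible from the shape of a given recursion. For instance, the relations for $\mathbf5_2$ in \cite[Section 3.4]{P2} compute the inverted Habiro coefficient $a_{-4}$ by dividing by $(1-q^3)(1+q^2+q^3+q^4)$. The second factor is not a unit of $R$, and it cancels only after the earlier relations are substituted. A classical counterpart of Theorem \ref{thm:main} is the fact that the edge polynomials of the $A$-polynomial vanish only at roots of unity \cite{CCGLS}.
\end{rmk}

\section{From the loop expansion to $q$-series}\label{sec:series}
Asymptotic expansions at $\zeta$ are taken radially: $q=\zeta e^\hbar$ and $\hbar\to0^-$.

\begin{thm}\label{thm:series}
For every knot $K$ and every $Z$ as above, there is a series $f_K(x,q)=\sum_{m\in\Z}g_m(q)x^m$ with the following properties.
\begin{enumerate}
\item Each $g_m$ lies in $\Z((q))$ and converges for $0<|q|<1$.
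\item For every $\zeta\in Z$, the asymptotic expansion of $g_m$ at $\zeta$ is $f_m^\zeta(\hbar)$.
\item Every $R$-linear relation among the $f_m$ holds among the $g_m$. In particular, $f_K$ is annihilated by every recursion of $K$.
\end{enumerate}
\end{thm}

Take $Z$ to be the set of all roots of unity. By (2) and \eqref{eq:ADO}, the coefficientwise limit of $f_K$ at $\zeta$ is the expansion of $\mathrm{ADO}_p(x)/\Delta_K(x^p)$, as predicted in \cite{GHNPPS}. The expansion of $J_K^\zeta$ at $x=\infty$ is $\sum f_m^\zeta x^{-m}$, and it is also annihilated by every recursion. By (3), so is $f_K(x^{-1},q)$. Hence $\frac12\bigl(f_K(x,q)+f_K(x^{-1},q)\bigr)$ is annihilated by the quantum $A$-polynomial, and at $q=1$ it tends to the symmetric expansion of $1/\Delta_K$. These are the two assertions of \cite[Conjecture 1.6]{GM}.

The proof combines Theorem \ref{thm:main} with the classical Borel--Ritt construction, followed by a rounding step.

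\begin{lem}\label{lem:Ritt}
Let $\Phi^\zeta\in\C[[\hbar]]$ be given for $\zeta\in Z$, with $\Phi^{\bar\zeta}=\overline{\Phi^\zeta}$. There is a series $G\in\Z[[q]]$, convergent for $|q|<1$, whose asymptotic expansion at each $\zeta\in Z$ is $\Phi^\zeta$.
\end{lem}

\begin{proof}
List the pairs $(\zeta,j)\in Z\times\Z_{\ge0}$ as $(\zeta_k,j_k)$, $k\ge1$, so that for each $\zeta$ the values of $j$ occur in increasing order. The polynomial $P_k=\prod_{i<k}(q-\zeta_i)$ vanishes at $\zeta_k$ to order exactly $j_k$. Put
\[
H_k=c_kP_k(q)\Bigl(1-\exp\frac{-\epsilon_k}{1-q/\zeta_k}\Bigr),\qquad\epsilon_k>0.
\]
The exponential has zero asymptotic expansion at $\zeta_k$ and is holomorphic at the other roots of unity. Inductively, choose $c_k$ so that $H_1+\dots+H_k$ has the prescribed coefficient of $\hbar^{j_k}$ at $\zeta_k$. This does not disturb the earlier conditions. Then choose $\epsilon_k$ with $|c_k|\epsilon_k\le4^{-k}$.

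Since $|1-e^{-z}|\le|z|$ for $\operatorname{Re}z\ge0$, and $|P_k|\le2^{k-n}|P_n|$ on the disc for $k\ge n$, we have
\[
\sum_{k\ge n}|H_k(q)|\le\frac{|P_n(q)|}{1-|q|}\qquad(|q|<1).
\]
The order of vanishing of $P_n$ at each $\zeta\in Z$ tends to infinity with $n$. So $H=\sum H_k$ is holomorphic in the disc and has the prescribed expansions. Averaging $H(q)$ with $\overline{H(\bar q)}$, we may assume that its Taylor coefficients are real.

Write $H/(q)_\infty=\sum h_nq^n$, and put $G=(q)_\infty\sum\lfloor h_n\rfloor q^n\in\Z[[q]]$. Then
\[
|G-H|\le\frac{|(q)_\infty|}{1-|q|}.
\]
By the modularity of the Dedekind eta function, the right side decays exponentially in $1/|\hbar|$ at every root of unity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:series}]
Uniqueness in Proposition \ref{prop:loop} gives $f_m^{\bar\zeta}=\overline{f_m^\zeta}$. The basis vectors $\Phi_i$ of Theorem \ref{thm:main} inherit this symmetry. Choose $G_i$ for $\Phi_i$ by Lemma \ref{lem:Ritt}, and set
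\[
f_K(x,q)=\sum_{i=1}^rG_i(q)F_i(x,q).
\]
Elements of $R$ lie in $\Z((q))$ and are holomorphic for $0<|q|<1$, which gives (1). Asymptotic expansions may be multiplied by rational functions, which gives (2). The $R$-linear map $\Phi_i\mapsto G_i$ sends $f_m$ to $g_m$, which together with \eqref{eq:rec} gives (3).
\end{proof}

\begin{rmk}
Conversely, a series satisfying (1)--(3) defines an $R$-linear map on $N_K^Z$, so it equals $\sum G_iF_i$ for some $G_i\in\Z((q))$ asymptotic to $\Phi_i$. The proof therefore describes all such series. They are never unique, because one may add $(q)_\infty$ to any $G_i$; the same ambiguity is pointed out for closed manifolds in \cite{GM}. If $Z=\{1\}$ and all $f_m$ are Laurent polynomials, we can take $g_m=f_m$, which recovers the series of \cite{P2}.
\end{rmk}

\section{Inverted Habiro series}\label{sec:Habiro}
In this section $Z=\{1\}$. Put $z=x+x^{-1}-2$, and for $m\ge0$ let
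\[
\sigma_m=\prod_{j=1}^m(x+x^{-1}-q^j-q^{-j}),\qquad\sigma_{-m}=\prod_{j=0}^{m-1}(x+x^{-1}-q^j-q^{-j})^{-1}.
\]
Habiro's expansion is $J_K^1=\sum_{m\ge0}a_m\sigma_m$. Following \cite{P2}, an \emph{inverted Habiro series} is a series $-\sum_{m\ge1}a_{-m}\sigma_{-m}$, expanded at $x=0$. Since $\sigma_{-m}\in x^m+x^{m+1}\Z[q^{\pm1}][[x]]$, a series has this form exactly when it involves only positive powers of $x$.

\subsection{The knot $\mathbf5_2$ and Borel summation}
\begin{eg}[A knot of rank two]
For $\mathbf5_2$, with the handedness used in \cite{P2}, the formula of Habiro and Masbaum \cite{Mas} is
\begin{equation}\label{eq:52}
a_m=(-1)^mq^{m(m+3)/2}\sum_{k\ge0}q^{k(k+1)}\qbin mk .
\end{equation}
At each order in $\hbar$, the summand is $\binom mk$ times a polynomial in $m$ and $k$, for all $m\in\Z$. Define the sum for every $m\in\Z$ by applying this polynomial, with $k$ replaced by $\beta\partial_\beta$, to $(1+\beta)^m$ at $\beta=1$. In other words, take the Abel sum at each order.

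Then each $\hbar$-coefficient of $a_m\sigma_m$ is a finite sum of terms $P(m)(-2z)^mz^{-s}$, with $P$ a polynomial, and the same formula holds for all $m\in\Z$. The sums $\sum_{m\ge0}P(m)t^m$ and $-\sum_{m<0}P(m)t^m$ are expansions of the same rational function. Hence the expansion of $J^1_K$ at $x=0$ is $-\sum_{m\ge1}a_{-m}\sigma_{-m}$.

Let $\psi(\hbar)$ be the Abel sum of $\sum_{k\ge0}(-1)^kq^{k(k+1)/2}$. Putting $\beta=e^t$ gives
\begin{equation}\label{eq:psi}
\psi(\hbar)=e^{-\hbar/8}\exp\Bigl(\frac\hbar2\partial_t^2\Bigr)\frac1{2\cosh(t/2)}\Big|_{t=0}.
\end{equation}
We have $\qbin{-m}k=(-1)^kq^{-mk-k(k-1)/2}(q^{k+1})_{m-1}/(q)_{m-1}$. The relation $\psi_m=1-q^{m+1}\psi_{m+1}$ from the introduction then shows that every $a_{-m}$ lies in $R+R\psi$. In particular,
\[
a_{-1}=-q^{-1}\psi,\qquad a_{-2}=\frac{1-(1+q)\psi}{q(1-q)}.
\]
The series \eqref{eq:psi} diverges, so it is not a rational function of $q$. Thus $N_{\mathbf5_2}=R\oplus R\psi$. Replacing $\psi$ by the convergent $q$-series $\sum(-1)^kq^{k(k+1)/2}$ gives the value of $a_{-1}$ found in \cite{P2}.
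\end{eg}

\begin{prop}
For the mirror of $\mathbf5_2$, the coefficient $f_1$ is Borel summable in the direction $0<q<1$. Its Borel sum is not a power of $q$ times a convergent Laurent series in $q$.
\end{prop}

\begin{proof}
Put $h=-\hbar>0$. By the example, $f_1=q\,\psi(h)$. By \eqref{eq:psi}, this is the asymptotic expansion of
\[
\frac{q^{9/8}}{\sqrt{2\pi h}}\int_{\mathbb R}\frac{e^{-t^2/2h}\,dt}{2\cosh(t/2)} .
\]
The substitution $s=t^2/2$ turns the integral into the Laplace transform of a constant times $s^{-1/2}/\cosh\sqrt{s/2}$, whose poles lie on the negative axis. So this function is the Borel sum. As $q\to0^+$ it is asymptotic to $q^{9/8}\sqrt{\pi/(2|\log q|)}$, and the logarithm excludes a Laurent series.
\end{proof}

Such Mordell integrals are familiar from the study of orientation reversal \cite{CDGG}. We include the computation because it shows that \cite[Conjecture 1.5]{GM} needs a correction, and Theorem \ref{thm:main} supplies one. Any $R$-linear summation method defined on $N_K$ produces a linear combination of the integral series $F_1,\dots,F_r$, with coefficients independent of $x$.

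\subsection{Existence of inverted Habiro series}
Conjecture 2 of \cite{P2} predicts that $f_K$ is an inverted Habiro series whenever $\Delta_K\ne1$.

\begin{prop}
\begin{enumerate}
\item If $K$ has genus $g\ge1$ and $\deg\Delta_K=g$, then $f_m=0$ for $m<g$. Hence every series in Theorem \ref{thm:series} is an inverted Habiro series with $a_{-m}\in\Z((q))$.
\item Let $K$ be the connected sum of a trefoil and the pretzel knot $P(-3,5,7)$. Then $\Delta_K\ne1$, but $f_m\ne0$ for arbitrarily negative $m$. Hence no inverted Habiro series has the Melvin--Morton--Rozansky expansion of $K$ as its asymptotic expansion.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Rozansky \cite{R} proved that $J_K^1\in\Z[x^{\pm1},\Delta_K^{-1}][[q-1]]$. Fix a prime $l$ that does not divide the leading coefficient of $\Delta_K$. Then $f_m\in\Z_l[[q-1]]$. Let $\zeta$ have order $p=l^k$, put $\mathcal O=\Z_l[\zeta]$, and let $B$ be the $l$-adic completion of $\mathcal O[x^{\pm1},\Delta_K^{-1}]$.

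The sum \eqref{eq:state}, with $x$ free, converges in $\Z[[q-1,x-1]]$. Setting $q=\zeta$ in it shows that $J_K^1|_{q=\zeta}=J_K^\zeta(x,0)$ in $\mathcal O[[x-1]]$. Both sides lie in $B$, by \eqref{eq:ADO} and the congruence $\Delta_K(x^p)\equiv\Delta_K(x)^p$ modulo $l$. The map $B\to\mathcal O[[x-1]]$ is injective, because it is injective modulo the maximal ideal of $\mathcal O$. So the equality holds in $B$, and we may expand it at $x=0$.

By \cite{LV}, the span of $\mathrm{ADO}_p$ is at most $2g(p-1)$. By symmetry, $J_K^\zeta(x,0)=O(x^{pg-(p-1)g})=O(x^g)$. Thus for $m<g$ the series $f_m\in\Z_l[[q-1]]$ vanishes at infinitely many roots of unity of $l$-power order. By the Weierstrass preparation theorem it is zero.

(2) The knot $K_0=P(-3,5,7)$ has $\Delta_{K_0}=1$. The expansion of a trefoil is a unit of $\Q[[\hbar]]((x))$, by \cite{GM}, and $J^1$ is multiplicative under connected sum. So if the powers of $x$ in $J_K^1$ were bounded below, the same would hold for $K_0$.

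The $\hbar$-coefficients of $J^1_{K_0}$ are symmetric Laurent polynomials. We would therefore have $J_{K_0,n}=\sum_{|m|\le M}f_m(\hbar)q^{mn}$ for some $M$ and all $n$. Solving a Vandermonde system gives $f_m\in\Q(q)$, so both extreme degrees of $J_{K_0,n}$ would be $O(n)$.

On the other hand, the standard diagram of $K_0$ is adequate on one side and has crossings of both signs. For a diagram that is adequate on one side, the corresponding extreme degree is $\pm c\,n^2/2+O(n)$, where $c$ is the number of crossings of one sign \cite{Le}. This is a contradiction.
\end{proof}

Part (1) applies to all nontrivial alternating knots. Part (2) shows that both positive and negative powers of $x$ must be allowed in Theorem \ref{thm:series}.

\section{Future directions}
Several questions remain.
\begin{itemize}
\item Is there a preferred choice of the series $G_1,\dots,G_r$ in Theorem \ref{thm:series}, for instance one with modular properties? Only these finitely many series stand between Theorem \ref{thm:main} and a canonical $F_K$.
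\item What is the topological meaning of the rank of $N_K$? Can it be bounded in terms of essential surfaces of slope $0$?
\item Does Theorem \ref{thm:main} extend to the several expansions of a link studied in \cite{PS}? How do the resulting modules behave under the $\infty$-surgery of \cite[Question 1]{P2}?
\item The skein module of a closed $3$-manifold is finite-dimensional for generic $q$ \cite{GJS}. Can the argument of Theorem \ref{thm:fin} show that it becomes finitely generated once the elements $1-q^k$ are inverted?
\end{itemize}

\begin{thebibliography}{GHNPPS}
\bibitem[BG]{BG} D.~Bar-Natan and S.~Garoufalidis, \emph{On the Melvin--Morton--Rozansky conjecture}, Invent. Math. 125 (1996).
\bibitem[BS]{BS} R.~Bieri and R.~Strebel, \emph{Valuations and finitely presented metabelian groups}, Proc. London Math. Soc. 41 (1980).
\bibitem[CCGLS]{CCGLS} D.~Cooper, M.~Culler, H.~Gillet, D.~Long and P.~Shalen, \emph{Plane curves associated to character varieties of 3-manifolds}, Invent. Math. 118 (1994).
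\bibitem[CDGG]{CDGG} O.~Costin, G.~Dunne, A.~Gruen and S.~Gukov, \emph{Going to the other side via the resurgent bridge}, arXiv:2310.12317.
\bibitem[GL]{GL} S.~Garoufalidis and T.~L\^e, \emph{The colored Jones function is $q$-holonomic}, Geom. Topol. 9 (2005).
\bibitem[GW]{GW} S.~Garoufalidis and C.~Wheeler, \emph{A lift of the colored Jones polynomial of a knot}, arXiv:2603.01619.
\bibitem[Go]{Go} I.~J.~Good, \emph{Generalizations to several variables of Lagrange's expansion, with applications to stochastic processes}, Proc. Cambridge Philos. Soc. 56 (1960).
\bibitem[GHNPPS]{GHNPPS} S.~Gukov, P.-S.~Hsin, H.~Nakajima, S.~Park, D.~Pei and N.~Sopenko, \emph{Rozansky--Witten geometry of Coulomb branches and logarithmic knot invariants}, J. Geom. Phys. 168 (2021).
\bibitem[GM]{GM} S.~Gukov and C.~Manolescu, \emph{A two-variable series for knot complements}, Quantum Topol. 12 (2021).
\bibitem[GPPV]{GPPV} S.~Gukov, D.~Pei, P.~Putrov and C.~Vafa, \emph{BPS spectra and 3-manifold invariants}, J. Knot Theory Ramifications 29 (2020).
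\bibitem[GJS]{GJS} S.~Gunningham, D.~Jordan and P.~Safronov, \emph{The finiteness conjecture for skein modules}, Invent. Math. 232 (2023).
\bibitem[Hab]{Hab} K.~Habiro, \emph{A unified Witten--Reshetikhin--Turaev invariant for integral homology spheres}, Invent. Math. 171 (2008).
\bibitem[Le]{Le} T.~L\^e, \emph{The colored Jones polynomial and the $A$-polynomial of knots}, Adv. Math. 207 (2006).
\bibitem[LV]{LV} D.~L\'opez Neumann and R.~van der Veen, \emph{Genus bounds for twisted quantum invariants}, arXiv:2211.15010.
\bibitem[Mas]{Mas} G.~Masbaum, \emph{Skein-theoretical derivation of some formulas of Habiro}, Algebr. Geom. Topol. 3 (2003).
\bibitem[OSSS]{OSSS} P.~Orland, L.~San Mart\'in Su\'arez, T.~Saunders-A'Court and J.~Svoboda, \emph{Quantum invariants and fiberedness}, arXiv:2512.23700.
\bibitem[P1]{P1} S.~Park, \emph{Large color $R$-matrix for knot complements and strange identities}, J. Knot Theory Ramifications 29 (2020).
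\bibitem[P2]{P2} S.~Park, \emph{Inverted state sums, inverted Habiro series, and indefinite theta functions}, arXiv:2106.03942.
\bibitem[P3]{P3} S.~Park, \emph{Flow loops and quantum groups}, arXiv:2605.21382.
\bibitem[PS]{PS} D.~Passaro and L.~San Mart\'in Su\'arez, \emph{Quantum invariants indexed by fibered faces of the Thurston polytope}, arXiv:2609.12311.
\bibitem[R]{R} L.~Rozansky, \emph{The universal $R$-matrix, Burau representation, and the Melvin--Morton expansion of the colored Jones polynomial}, Adv. Math. 134 (1998).
\bibitem[W]{W} S.~Willetts, \emph{A unification of the ADO and colored Jones polynomials of a knot}, Quantum Topol. 13 (2022).
\end{thebibliography}

\end{document}
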